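\documentclass[12pt,a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,tikz}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{remark}[lemma]{Remark}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\eps}{{\varepsilon}}
\newcommand{\sig}{{\sigma}}
\newcommand{\nests}{{\langle 11\langle 1\rangle\rangle}}
\newcommand{\pos}[1]{\mathbf{(#1)}}
\newcommand{\proofend}{\hfill$\Box$\bigskip}

\begin{document}
\title{VIRO THEOREM FOR PLANE CURVES\\ FAILS WITHOUT CONVEXITY\footnote{2020
Mathematics Subject Classification: Primary 14P25. Secondary 14H50, 52B20}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a T-curve of degree $12$ which is not isotopic in $\R P^2$ to any
nonsingular real algebraic curve of degree $12$. The triangulation is primitive,
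and the isotopy is not required to respect the coordinate axes or any
orientation. Thus the convexity hypothesis cannot be removed from the Viro
theorem for plane curves, even if only the arrangement of ovals is considered.
The proof rests on a restriction, valid in all degrees, on the position of a
dividing algebraic curve with respect to a real cubic.
\end{abstract}

\section*{Introduction}

Combinatorial patchworking assigns a piecewise-linear curve in $\R P^2$, called a
{\it T-curve of degree}~$d$, to a lattice triangulation of the triangle $T_d$ with
vertices $(0,0)$, $(d,0)$, $(0,d)$ and a choice of signs at the vertices of the
triangulation. Viro \cite{Vi1} (see also \cite{IV}) proved that this curve is
isotopic to a nonsingular real algebraic curve of degree $d$ if the triangulation
is {\it convex}, {\it i.e.}, if its triangles are the linearity domains of a convex
piecewise-linear function. The construction itself makes no use of convexity. This
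leads to the following question, studied by De Loera and Wicklin \cite{DW} and by
Itenberg and Shustin \cite{IS1}.

\begin{quote}
{\it Is every T-curve of degree $d$ isotopic in $\R P^2$ to a nonsingular real
algebraic curve of degree $d$?}
\end{quote}

Several results show that a counterexample has to be well hidden. There is none
in degrees up to $6$ \cite{DW}. Every T-curve is the real part of a flexible curve
\cite{IS1}, so it satisfies all the restrictions of topological origin. Under
rather general assumptions, non-convex patchworking even produces
pseudo-holomorphic curves \cite{IS2}. For trigonal curves the convexity hypothesis
is superfluous \cite{BB1}, and the bounds on Betti numbers known for convex
primitive patchworks remain true for non-convex ones \cite{BLR}.

The published negative results concern structures finer than the isotopy type.
Bertrand and Brugall\'e \cite{BB2} found patchworks (not combinatorial ones) on
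ruled surfaces whose position with respect to the ruling is not algebraic.
Orevkov \cite{O1} constructed real pseudo-holomorphic plane curves with
non-algebraic complex orientations. The result closest to ours is his recent
example \cite{O2} of a T-curve of degree $4$ whose arrangement with respect to the
three coordinate axes is not algebraic. Without the axes, that curve is isotopic
to an algebraic quartic. For the converse problem, of realizing algebraic curves
as T-curves, see \cite{G}.

We answer the question in the negative. A triangulation is called {\it primitive}
if all its triangles have area $1/2$. The symbol $\nests$ denotes the arrangement
of $22$ ovals in which eleven ovals lie outside one another and each of them
surrounds exactly one other oval.

\begin{thmA}
There exist a primitive triangulation of $T_{12}$ and a distribution of signs at
its vertices such that the resulting T-curve is not isotopic in $\R P^2$ to the
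real part of any nonsingular real algebraic curve of degree $12$. This T-curve has
the arrangement $\nests$.
\end{thmA}

T-curves are real parts of real C-curves in the sense of \cite{IS1}. So, for
$n=2$, Theorem~A also gives negative answers to Questions 2 and 3 of that paper,
which ask whether real C-hypersurfaces in $\C P^n$ are algebraic up to isotopy of
the real part and up to equivariant isotopy.

By \cite{IS1}, no restriction valid for flexible curves can distinguish a T-curve
from the algebraic curves. We use the following one. An annulus bounded by two
ovals of a dividing curve, and containing no other ovals, is called {\it positive}
if a complex orientation of these two ovals is induced by an orientation of the
annulus.

\begin{thmB}
Let $A$ be a nonsingular dividing real plane curve, and let $C$ be a nonsingular
real cubic transversal to $A$. Assume that each empty oval of $A$ either bounds a
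closed disc meeting $\R C$, or is the inner oval of a positive annulus. Then
$\R C$ meets the closure of every positive annulus of $A$.
\end{thmB}

To prove Theorem B, we join $A$ by a pencil to the union of $C$ and a suitable
curve $B$ of degree $\deg A-3$. If some positive annulus avoids $\R C$, then $B$
can be chosen so that no degeneration occurs on the way. In that case $B$ inherits
the annulus, and the degree can be lowered indefinitely, which is absurd.

Three of the ideas involved come from earlier work.
\begin{itemize}
\item Following a pencil up to its first singular member is the
Hilbert--Rohn--Gudkov method; see \cite{OS,O2}.
\item The comparison of a complex orientation with the orientation defined by an
adjoint curve is the basis of Orevkov's inequalities \cite{O1}.
\item Kenyon and Okounkov \cite{KO} deformed Harnack curves by means of
holomorphic differentials, keeping fixed their intersection with the coordinate
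triangle. Here that triangle is replaced by the cubic $C$.
\end{itemize}

Section 1 contains the construction of the T-curve; it can be checked by hand.
Theorem~B is proved in section 2. In section 3 we apply it to curves of degree
$12$ and complete the proof of Theorem A.

\section{Construction of the T-curve}

\subsection{Notations and definitions}

Let $\tau$ be a triangulation of $T_d$ with integer vertices, and let $\sig$ assign
a sign $\pm1$ to each vertex. Reflect $\tau$ in the coordinate axes, and extend
$\sig$ by the rule
$$\sig(\eps_1i,\eps_2j)=\eps_1^i\eps_2^j\,\sig(i,j),\qquad \eps_1,\eps_2=\pm1 .$$
The four copies of $T_d$ are called {\it quadrants} and are denoted by $Q_{++}$,
$Q_{+-}$, $Q_{-+}$, $Q_{--}$. They form a square, which becomes $\R P^2$ after
antipodal points of its boundary are identified. In particular, the hypotenuse of
$Q_{++}$ is glued to that of $Q_{--}$, and the hypotenuse of $Q_{+-}$ to that of
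$Q_{-+}$. The T-curve $\Gamma(\tau,\sig)\subset\R P^2$ is the union of those
midlines of the triangles which separate vertices of opposite signs.

If $d$ is even, identified vertices have the same sign. Let $P$ be the subcomplex
of $\R P^2$ formed by the vertices, edges and triangles all of whose vertices are
positive. Then $\Gamma(\tau,\sig)$ is the boundary of a regular neighborhood
of $P$.

We call an integer point {\it even} if both its coordinates are even, and {\it odd}
if both are odd. An even vertex has the same sign in all four quadrants. An odd
vertex $w$ is positive exactly in $Q_{++}$ and $Q_{--}$ if $\sig(w)=+1$, and
exactly in $Q_{+-}$ and $Q_{-+}$ if $\sig(w)=-1$. We refer to the copies of a
vertex by its coordinates in $T_d$.

\subsection{Triangulation and signs}

First we describe a triangulation $\tau_0$ of $T_{12}$ whose vertices are the $28$
even and the $21$ odd points; see Figure \ref{fig}. Each of its triangles has one
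odd and two even vertices. Table \ref{tab} gives the link of every odd vertex $w$
in counterclockwise order. The link is a closed quadrilateral if $w$ is interior,
and a path of two edges if $w$ lies on the hypotenuse. The triangles of $\tau_0$
are the cones with vertex $w$ over the edges of the link.

\begin{table}[ht]
\centering\footnotesize
$\begin{array}{c|c|l||c|c|l}
w&\sig&\text{link of } w&w&\sig&\text{link of } w\\ \hline
(3,3)&+&(0,4),\pos{4,2},(4,4),\pos{2,4}&(1,7)&-&\pos{0,6},(4,8),(2,8),(0,8)\\
(5,3)&+&(4,0),\pos{6,4},(4,4),\pos{4,2}&(9,1)&+&(8,0),\pos{10,0},\pos{10,2},(8,2)\\
(5,5)&+&(8,4),\pos{4,6},(4,4),\pos{6,4}&(1,9)&+&(0,8),(2,8),\pos{2,10},\pos{0,10}\\
(3,5)&+&(4,8),\pos{2,4},(4,4),\pos{4,6}&&&\\
(3,1)&-&\pos{2,0},(4,0),\pos{4,2},(2,2)&&&\\
(1,3)&-&\pos{2,0},(2,2),\pos{4,2},(0,4)&&&\text{on the hypotenuse:}\\
(1,1)&-&(0,0),\pos{2,0},(0,4),(0,2)&(7,5)&-&(6,6),\pos{4,6},(8,4)\\
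(5,1)&-&(4,0),\pos{6,0},(6,2),\pos{6,4}&(5,7)&-&(4,8),\pos{4,6},(6,6)\\
(7,3)&-&\pos{6,0},(8,4),\pos{6,4},(6,2)&(9,3)&+&(8,4),(8,2),\pos{10,2}\\
(7,1)&-&\pos{6,0},(8,0),(8,2),(8,4)&(3,9)&+&\pos{2,10},(2,8),(4,8)\\
(1,5)&-&(0,4),\pos{2,4},(2,6),\pos{0,6}&(11,1)&-&\pos{10,2},\pos{10,0},(12,0)\\
(3,7)&-&(4,8),\pos{0,6},(2,6),\pos{2,4}&(1,11)&-&(0,12),\pos{0,10},\pos{2,10}
\end{array}$
\caption{The triangulation $\tau_0$. Positive even vertices are in boldface.}
\label{tab}
\end{table}

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=0.72]
\foreach \pw/\pa/\pb/\pc/\pd in {%
{3,3}/{0,4}/{4,2}/{4,4}/{2,4},{5,3}/{4,0}/{6,4}/{4,4}/{4,2},%
{5,5}/{8,4}/{4,6}/{4,4}/{6,4},{3,5}/{4,8}/{2,4}/{4,4}/{4,6},%
{3,1}/{2,0}/{4,0}/{4,2}/{2,2},{1,3}/{2,0}/{2,2}/{4,2}/{0,4},%
{1,1}/{0,0}/{2,0}/{0,4}/{0,2},{5,1}/{4,0}/{6,0}/{6,2}/{6,4},%
{7,3}/{6,0}/{8,4}/{6,4}/{6,2},{7,1}/{6,0}/{8,0}/{8,2}/{8,4},%
{1,5}/{0,4}/{2,4}/{2,6}/{0,6},{3,7}/{4,8}/{0,6}/{2,6}/{2,4},%
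{1,7}/{0,6}/{4,8}/{2,8}/{0,8},{9,1}/{8,0}/{10,0}/{10,2}/{8,2},%
{1,9}/{0,8}/{2,8}/{2,10}/{0,10}}
{\draw (\pa)--(\pb)--(\pc)--(\pd)--cycle;
 \draw (\pa)--(\pw)--(\pb) (\pc)--(\pw)--(\pd);}
\foreach \pw/\pa/\pb/\pc in {%
{7,5}/{6,6}/{4,6}/{8,4},{5,7}/{4,8}/{4,6}/{6,6},%
{9,3}/{8,4}/{8,2}/{10,2},{3,9}/{2,10}/{2,8}/{4,8},%
{11,1}/{10,2}/{10,0}/{12,0},{1,11}/{0,12}/{0,10}/{2,10}}
{\draw (\pa)--(\pb)--(\pc)--cycle; \draw (\pw)--(\pb);}
\begin{scope}[line width=1.8pt,line join=round]
\draw (4,2)--(6,4)--(4,6)--(2,4)--cycle;
\draw (2,0)--(3,1)--(4,2)--(1,3)--cycle;
\draw (6,0)--(7,3)--(6,4)--(5,1)--cycle;
\draw (0,6)--(1,5)--(2,4)--(3,7)--cycle;
\draw (7,5)--(4,6)--(5,7) (10,0)--(10,2) (0,10)--(2,10);
\end{scope}
\foreach \pa in {{2,0},{6,0},{10,0},{10,2},{0,6},{0,10},{2,10},{4,2},{6,4},{4,6},%
{2,4},{3,3},{5,3},{5,5},{3,5},{9,1},{9,3},{1,9},{3,9}}
{\filldraw (\pa) circle (0.15);}
\foreach \pa in {{0,0},{4,0},{8,0},{12,0},{0,2},{2,2},{6,2},{8,2},{0,4},{4,4},%
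{8,4},{2,6},{6,6},{0,8},{2,8},{4,8},{0,12},{1,1},{3,1},{5,1},{7,1},{11,1},%
{1,3},{7,3},{1,5},{7,5},{1,7},{3,7},{5,7},{1,11}}
{\filldraw[fill=white] (\pa) circle (0.15);}
\foreach \pa in {2,4,6,8,10,12}
{\node at (\pa,-0.55) {\scriptsize\pa}; \node at (-0.6,\pa) {\scriptsize\pa};}
\end{tikzpicture}
\caption{The triangulation $\tau_0$. Black vertices have $\sig=+1$.
Thick edges give the cycles of Proposition \ref{p1}.}
\label{fig}
\end{figure}

The table describes $72$ positively oriented triangles, each of area $1$. An edge
of a link which does not lie on a coordinate axis occurs exactly twice, with
opposite directions, and the boundaries of the triangles add up to
$\partial T_{12}$. Hence these triangles do form a triangulation of $T_{12}$.

The signs of the odd vertices are given in the table. The positive even vertices
are
$$(4,2),\ (6,4),\ (4,6),\ (2,4),\ (2,0),\ (6,0),\ (0,6),\ (10,0),\ (10,2),\
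(0,10),\ (2,10),$$
and all other even vertices are negative. Denote this distribution by $\sig_0$.

\begin{proposition}\label{p1}
The curve $\Gamma(\tau_0,\sig_0)$ has the arrangement $\nests$.
\end{proposition}

{\bf Proof.}
No two odd vertices are adjacent, and the only edges of $\tau_0$ joining two
positive even vertices are $[(10,0),(10,2)]$ and $[(0,10),(2,10)]$. Hence $P$
consists of the copies of these two edges and of the positive even vertices,
together with the cones from the positive copies of odd vertices over the boldface
parts of their links. Its components are the following.

(i) In each of $Q_{++}$ and $Q_{--}$, the cycle
$$(4,2),\ (5,3),\ (6,4),\ (5,5),\ (4,6),\ (3,5),\ (2,4),\ (3,3),$$
which is the link of $(4,4)$. This gives two components.

(ii) In each of $Q_{+-}$ and $Q_{-+}$, the three cycles
$$\begin{array}{ll}
(2,0),\ (3,1),\ (4,2),\ (1,3),&\text{the link of }(2,2),\\
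(6,0),\ (7,3),\ (6,4),\ (5,1),&\text{the link of }(6,2),\\
(0,6),\ (1,5),\ (2,4),\ (3,7),&\text{the link of }(2,6),
\end{array}$$
with one pendant edge each, ending at $(1,1)$, $(7,1)$, $(1,7)$, respectively. The
copies of $(2,0)$, $(6,0)$, $(0,6)$ also belong to $Q_{++}$ or $Q_{--}$, but they
have no positive neighbors in those quadrants. This gives six components.

(iii) The two copies of the path $(7,5)$, $(4,6)$, $(5,7)$ lying in $Q_{+-}$ and
$Q_{-+}$. They are glued along the hypotenuse into one cycle, the link of a copy
of $(6,6)$.

(iv) The four copies of the edge $[(10,0),(10,2)]$, which form a cycle around the
negative vertex $(12,0)$. Attached to this cycle are four triangles (with third
vertex $(9,1)$ in $Q_{++}$, $Q_{--}$ and $(11,1)$ in $Q_{+-}$, $Q_{-+}$) and a
pendant edge ending at $(9,3)$. The component collapses onto the cycle. There is a
symmetric component around $(0,12)$.

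So $P$ has $2+6+1+2=11$ components. Each of them collapses onto a circle, and this
circle bounds a disc disjoint from the other components. Therefore a regular
neighborhood of $P$ consists of eleven annuli lying outside one another.
\proofend

\subsection{Primitive refinement}

Each triangle of $\tau_0$ has exactly one side with even endpoints. Cut the
triangle in two by joining the midpoint of this side to the opposite vertex. All
new triangles have integer vertices and area $1/2$, so we obtain a primitive
triangulation $\tau$ of $T_{12}$.

\begin{proposition}\label{p2}
For any extension $\sig$ of $\sig_0$ to the vertices of $\tau$, the curve
$\Gamma(\tau,\sig)$ has the arrangement $\nests$.
\end{proposition}

{\bf Proof.}
Let $[u,u']$ be a copy in $\R P^2$ of an edge of $\tau_0$ with even endpoints. The
two adjacent triangles form a quadrilateral $uwu'w'$ with odd vertices $w,w'$, and
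these quadrilaterals tile $\R P^2$. We claim that either $u,u'$ or $w,w'$ have
opposite signs.

If $[u,u']$ lies on a coordinate axis, then $w'$ is the mirror image of $w$, and
the claim holds. Among the other edges, those whose endpoints have equal signs are
$$[(8,0),(8,2)],\qquad [(8,2),(8,4)],\qquad [(10,0),(10,2)],$$
and their images under $(i,j)\mapsto(j,i)$. The corresponding pairs $w,w'$ are
$$(7,1),\ (9,1);\qquad (7,1),\ (9,3);\qquad (9,1),\ (11,1),$$
and their images. In each pair the values of $\sig_0$ are opposite, so the signs
are opposite in every quadrant. The claim follows.

Consequently, the sign changes exactly twice along the boundary of each
quadrilateral. Both $\Gamma(\tau_0,\sig_0)$ and $\Gamma(\tau,\sig)$ then meet the
quadrilateral in a single arc, and the two arcs have the same endpoints. Hence the
two curves are isotopic.
\proofend

\section{Dividing curves and cubics}

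\subsection{Complex orientations}\label{s21}

In this section all curves are algebraic. We identify a curve $A$ with its set of
complex points and write $\R A$ for its real part. A nonsingular real curve $A$ is
{\it dividing} (or {\it of type I}) if $A\setminus\R A$ is disconnected. Then
$A\setminus\R A$ consists of two {\it halves}, interchanged by the complex
conjugation, and each half induces a {\it complex orientation} on its boundary
$\R A$. The curve $A$ is dividing if and only if $A\setminus\R A$ has no nonempty
connected conjugation-invariant subset.

Two ovals, one inside the other, form a {\it positive} pair if their complex
orientation is induced by an orientation of the annulus between them, and a
{\it negative} pair otherwise. Let $\Pi^+$ and $\Pi^-$ be the numbers of such
pairs. For a dividing curve of degree $2k$ with $l$ ovals, Rokhlin's formula
\cite{Ro} states that
\begin{equation}\label{e1}
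2(\Pi^+-\Pi^-)=l-k^2 .
\end{equation}

Fix a nonsingular real cubic $C=\{G=0\}$. The form
$$\eta=\frac{x\,dy\wedge dz-y\,dx\wedge dz+z\,dx\wedge dy}{G}$$
is a real meromorphic $2$-form on $\C P^2$ with no zeros and with poles only on
$C$. It orients $\R P^2\setminus\R C$. Thus an oriented arc disjoint from $\R C$ has
a well-defined {\it left} side and {\it right} side.

Let $A$ be a dividing curve transversal to $C$, equipped with a complex
orientation. We use the following terminology.
\begin{itemize}
\item A {\it region} is a connected component of $\R P^2\setminus(\R A\cup\R C)$.
\item A region is {\it coherent} if it lies only on the left, or only on the right,
of the arcs of $\R A$ in its boundary.
\item An oval $O$ of $A$ is {\it bare} if it is disjoint from $\R C$ and its interior
is disjoint from $\R A\cup\R C$. We denote by $R(O)$ the region adjacent to $O$ from
outside.
\item A positive annulus is {\it free} if its closure is disjoint from $\R C$.
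\end{itemize}
Any region contained in a positive annulus is coherent. Indeed, the orientation
defined by $\eta$ on this region either agrees everywhere or disagrees everywhere
with a given orientation of the annulus.

\subsection{Pencils defined by adjoint curves}

\begin{lemma}\label{l1}
Let $A=\{F=0\}$ be a dividing curve of degree $d\ge4$ with a complex orientation.
Label each component of $\R A$ ``left'' or ``right'', using both labels. Then there
is a real form $D$ of degree $d-3$, without zeros on $\R A$, with the following
property. At $t=0$, the real part of the curve $\{F+tGD=0\}$ moves at each point of
$\R A\setminus\R C$, with nonzero normal velocity, to the side given by the label.
\end{lemma}

{\bf Proof.}
Let $A^+$ be the half of $A$ inducing the chosen orientation. Let $u$ be the
harmonic function on $A^+$ which equals $1$ on the components labeled ``right'' and
$0$ on the others. It is not constant. By Hopf's boundary point lemma, its outward
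normal derivative is strictly positive where $u=1$ and strictly negative where
$u=0$.

The holomorphic differential $\omega=*du-i\,du$ is real along $\R A$, so it extends
by reflection to a real holomorphic differential on $A$. For a positively directed
tangent vector $\xi$ to $\R A$, we have $\omega(\xi)>0$ on the components labeled
``right'' and $\omega(\xi)<0$ on the others.

Write $f,g$ for the restrictions of $F,G$ to the chart $z=1$. By the classical
description of holomorphic differentials on a nonsingular plane curve,
$\omega=h\,dx/f_y$, where $h$ is the restriction of a real form $D$ of degree $d-3$.
The zeros of $\omega$ are the zeros of $D$ on $A$, so none of them is real.

A velocity vector $v$ of the curve $f+tgh=0$ at $t=0$ satisfies $df(v)=-gh$. If
$\xi=\lambda(f_y,-f_x)$, then
$$\eta(v,\xi)=\frac{(dx\wedge dy)(v,\xi)}{g}=-\frac{\lambda\,df(v)}{g}
=\lambda h=\omega(\xi).$$
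By continuity, the equality $\eta(v,\xi)=\omega(\xi)$ holds on all of
$\R A\setminus\R C$. Thus $v$ points to the right where $\omega(\xi)>0$ and to the
left where $\omega(\xi)<0$.
\proofend

\begin{lemma}\label{l2}
Let $H$ be a form of degree $d\ge4$ without multiple factors. For all forms $F$ of
degree $d$ outside a proper algebraic subset, each curve $\{F+tH=0\}$, $t\in\C$, has
at most one singular point. This point is an ordinary node and does not lie on
$\{H=0\}$.
\end{lemma}

{\bf Proof.}
A general curve $\{F=0\}$ meets $\{H=0\}$ transversally at nonsingular points. Then
all the curves $\{F+tH=0\}$ are nonsingular along $\{H=0\}$.

For fixed $t$ and $p$, the condition that $\{F+tH=0\}$ has at $p$ a singularity
other than an ordinary node has codimension $4$ in the space of forms $F$, while
$(t,p)$ depends on $3$ parameters. For fixed $t$ and $p\ne q$, the condition that
both $p$ and $q$ are singular has codimension $6$, while $(t,p,q)$ depends on $5$
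parameters. So neither happens for a general $F$.
\proofend

\subsection{Lowering the degree}

The following form of Theorem B is suited to induction.

\begin{proposition}\label{p3}
Let $A$ be a nonsingular dividing curve transversal to $C$. Assume that
\begin{itemize}
\item[$(*)$] the regions $R(O)$, where $O$ runs over the bare ovals of $A$, are
coherent and pairwise distinct.
\end{itemize}
Then $A$ has no free positive annulus.
\end{proposition}

{\bf Proof.}
Suppose that $A=\{F=0\}$ is a counterexample of the least possible degree $d$, and
let $W$ be a free positive annulus of $A$. Since $A$ has two nested ovals, $d\ge4$.
We construct a counterexample of degree $d-3$.

\medskip
{\it Step 1. The labels.}
Call the two ovals bounding $W$ and all the bare ovals {\it special}. Label each
oval bounding $W$ by the side on which $W$ lies, and each bare oval $O$ by the side
on which $R(O)$ lies. There is no conflict: the outer oval of $W$ is not bare, and
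if the inner oval $O$ is bare, then $R(O)=W$. Thus the label of every special oval
points into a coherent region.

Since $W$ is coherent, its two ovals have the same label. Reversing the complex
orientation if necessary, we assume that this label is ``left''. Label all the
non-special components of $\R A$ ``right''.

We check that non-special components exist, so that both labels are used. Suppose
that they do not. Then $d=2k$ with $k\ge2$, and $\R A$ consists of $\partial W$ and
of $m$ further ovals, all of them bare. Each of these $m$ ovals lies either outside
the outer oval of $W$ or inside the inner one. In the latter case it forms one
positive and one negative pair with the ovals of $\partial W$. Hence
$\Pi^+-\Pi^-=1$, and (\ref{e1}) gives $m=k^2\ge4$.

On the other hand, $\R C$ consists of a one-sided circle and at most one oval, so
$\R P^2\setminus(\R C\cup\overline W)$ has at most three components. Removing
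disjoint closed discs does not disconnect them. Hence there are at most three
possibilities for the regions $R(O)$ of our $m$ ovals, and $(*)$ gives $m\le3$, a
contradiction.

\medskip
{\it Step 2. The pencil.}
Take a form $D$ as in Lemma \ref{l1}. After a small perturbation of $D$, the curve
$B=\{D=0\}$ is nonsingular and transversal to $C$. Put $H=GD$. After a small real
perturbation of $F$, the conclusion of Lemma \ref{l2} holds. These perturbations
preserve all our assumptions and the conclusion of Lemma \ref{l1}. Put
$$A_t=\{F+tH=0\},\qquad t\ge0 .$$
The form $F+tH$ coincides with $F$ on $B\cup C$. Therefore $A_t$ meets $C$
transversally at points independent of $t$, and $\R A_t$ is disjoint from $\R B$.

Let $[0,t_0)$, where $0<t_0\le\infty$, be the maximal interval on which $A_t$ is
nonsingular. For $t$ in this interval, $A_t$ is dividing and has a complex
orientation depending continuously on $t$. The arrangement of $\R A_t$ and $\R C$
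changes by an isotopy, which preserves bare ovals and coherent regions. We carry
the labels and the special ovals along this isotopy.

Since $H$ does not vanish on $\R A_t\setminus\R C$, the normal velocity of $\R A_t$
is nonzero there. So, for all $t<t_0$, each component moves to the side given by
its label. In particular,
\begin{itemize}
\item[(a)] every bare oval moves outwards;
\item[(b)] an arc moving to the left belongs to a special oval, and hence moves
into a coherent region.
\end{itemize}

\medskip
{\it Step 3. The pencil does not degenerate.}
Suppose that $t_0<\infty$. The curve $A_{t_0}$ has a single singular point $p$,
which is therefore real. It is an ordinary node, and $H(p)\ne0$. Near $p$, the curve
$A_t$ is given by the equation $\varphi=t$, where $\varphi=-F/H$. By the Morse lemma,
there are holomorphic coordinates $u,v$ in a ball $U$ centered at $p$, commuting
with the conjugation, in which $\varphi-t_0$ equals $u^2+v^2$, $-u^2-v^2$, or $uv$.
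We take $U$ disjoint from $\{H=0\}$, and consider $t$ slightly less than $t_0$.

(i) If $\varphi-t_0=u^2+v^2$, then $A_t\cap U$ is connected, conjugation-invariant
and has no real points. This is impossible, because $A_t$ is dividing.

(ii) If $\varphi-t_0=-u^2-v^2$, then $\R A_t\cap U$ is a bare oval which shrinks as
$t$ grows. This contradicts (a).

(iii) Let $\varphi-t_0=uv$. Then $\R A_t\cap U$ consists of the two branches of the
hyperbola $uv=t-t_0<0$. They cut $A_t\cap U$ into two conjugate connected pieces,
given by $\operatorname{Im}u>0$ and $\operatorname{Im}u<0$, which must lie in
different halves of $A_t$. Hence the complex orientation directs both branches
towards increasing $u$, or both towards decreasing $u$. In the real $(u,v)$-plane,
the point $p$ lies above one branch and below the other. So the region $R$
containing $p$ lies on the left of one branch and on the right of the other, and
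is not coherent. But both branches move into $R$, and so one of them moves to the
left. This contradicts (b).

Thus $t_0=\infty$.

\medskip
{\it Step 4. The curve $B$ is dividing.}
As $t\to\infty$, the curve $A_t=\{H+F/t=0\}$ tends to $B\cup C$. Remove from $\C P^2$
a conjugation-invariant union of small balls around the points of $B\cap C$.
Outside these balls, and for large $t$, the curve $A_t$ is a $C^1$-small equivariant
deformation of $B\cup C$. Let $B^\circ$ be the part of $B$ outside the balls. We
obtain an equivariant embedding $B^\circ\to A_t$.

Removing the balls does not disconnect any component of $B\setminus\R B$. If
$B\setminus\R B$ were connected, then $B^\circ\setminus\R B$ would give a connected
conjugation-invariant subset of $A_t\setminus\R A_t$, which is impossible. Hence $B$
is dividing, and the two halves of $B^\circ$ are embedded in different halves of
$A_t$. So we can choose the complex orientation of $\R B$ to be the limit of that
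of $\R A_t$.

\medskip
{\it Step 5. The curve $B$ satisfies $(*)$.}
Let $O'$ be a bare oval of $B$, and let $R'$ be the component of
$\R P^2\setminus(\R B\cup\R C)$ adjacent to it from outside. For large $t$, the curve
$\R A_t$ lies in a thin regular neighborhood $N$ of $\R B\cup\R C$, and $O'$ is
approximated by a bare oval $O$ of $A_t$. The set $R'\setminus N$ is connected and
is contained in $R(O)$.

Away from $B\cap C$, each arc of $\R B$ in the boundary of $R'$ is approximated by an
arc of $\R A_t$ with the same direction, and $R(O)$ is adjacent to the latter arc
from the same side as $R'$ is to the former. Since $R(O)$ is coherent, so is $R'$.
If two bare ovals of $B$ had the same region $R'$, then the approximating ovals of
$A_t$ would have the same region $R(O)$, contrary to $(*)$.

\medskip
{\it Step 6. The curve $B$ has a free positive annulus.}
On $\partial W$ we have $F=0$ and $H\ne0$. Hence $\R A_t\cap\partial W=\emptyset$ for
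all $t>0$. The two ovals of $\partial W$ move into $W$ at $t=0$. They can never leave
$W$ afterwards, and no other component can enter it. So, for all $t>0$, the set
$\R A_t\cap\overline W$ consists of exactly two ovals, each isotopic in $W$ to the
core circle, and they form a positive pair.

The compact set $\overline W$ is disjoint from $\R C$, and $\partial W$ is disjoint
from $\R B$. Therefore, for large $t$, the curve $\R B\cap W$ is $C^1$-close to
$\R A_t\cap W$. By Step 4, it consists of two ovals bounding a free positive
annulus.

\medskip
Thus $B$ is a counterexample of degree $d-3$, contrary to the choice of $d$.
\proofend

{\bf Proof of Theorem B.}
By assumption, every bare oval $O$ of $A$ is the inner oval of a positive annulus.
The region $R(O)$ is contained in this annulus, so it is coherent (see section
\ref{s21}). Different bare ovals give different annuli. Hence $(*)$ holds, and
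Proposition \ref{p3} applies.
\proofend

\section{Curves of degree 12}

An oval is called {\it even} if it lies inside an even number of other ovals. We
need the following classical extremal property of the strengthened Arnold
inequality; see \cite{Vi2}, or the list of restrictions in \cite[section 3.4]{IS1}.

\begin{quote}
{\it Let $k$ be even. If a nonsingular real plane curve of degree $2k$ has
$(k^2-3k+4)/2$ non-empty even ovals, then it is dividing.}
\end{quote}

\begin{proposition}\label{p4}
No nonsingular real algebraic curve of degree $12$ has the arrangement $\nests$.
\end{proposition}

{\bf Proof.}
Suppose that $A$ is such a curve. For $k=6$ we have $(k^2-3k+4)/2=11$, so $A$ is
dividing. Formula (\ref{e1}) gives $\Pi^+-\Pi^-=-7$, while $\Pi^++\Pi^-=11$. Thus
$A$ has two positive annuli $W_1,W_2$ and nine negative pairs. Let $O_1,\dots,O_9$
be the inner ovals of the negative pairs, and let $O_1',\dots,O_9'$ be the
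corresponding outer ovals.

(i) There is a nonsingular real cubic $C$ which is transversal to $A$ and meets each
of $O_1,\dots,O_9$. Indeed, the cubics which are singular or not transversal to $A$
form a family of dimension at most $8$, and each of them meets the irreducible
curve $A$ in finitely many points. Hence the $9$-tuples of points of $A$ lying on
such a cubic are contained in a proper subvariety of $A^9$. The set
$O_1\times\dots\times O_9$ is Zariski dense in $A^9$, so it contains a $9$-tuple
outside this subvariety. Take for $C$ a real cubic through these nine points.

The other two empty ovals of $A$ are the inner ovals of $W_1$ and $W_2$. So
Theorem B applies, and $\R C$ meets both $\overline W_1$ and $\overline W_2$.

(ii) We show that this contradicts the B\'ezout theorem, by which $A\cap C$ consists
of $36$ points. The real part of $C$ consists of a one-sided circle, which is not
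contained in any disc, and of at most one oval. If $\R C$ meets an oval of $A$, it
does so in at least two points.

Assume first that $\R C$ meets all of $O_1',\dots,O_9'$. Then the ovals $O_i$ and
$O_i'$ account for all the $36$ points, and $\R C$ does not meet $\partial W_1$ or
$\partial W_2$. So each of the disjoint annuli $W_1$, $W_2$ contains an oval of $C$,
which is impossible.

Assume now that $\R C$ misses some $O_i'$. A component of $\R C$ meeting $O_i$ then
lies inside $O_i'$, so it is the oval of $C$. Hence $\R C$ meets the other eight
ovals $O_j'$, and the negative pairs account for at least $34$ points. The annuli
$\overline W_1$ and $\overline W_2$ can only be met by the one-sided component of
$\R C$, which therefore crosses the outer ovals of both. This gives at least $38$
points, a contradiction.
\proofend

{\bf Proof of Theorem A.}
Combine Propositions \ref{p2} and \ref{p4}.
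\proofend

\begin{remark}
By the Viro theorem, neither $\tau_0$ nor $\tau$ is convex. The relevant part of
Figure \ref{fig} is the square with vertices $(4,0)$, $(8,4)$, $(4,8)$, $(0,4)$, in
which the central cycle is joined to the boundary with a twist, as in the standard
example of a non-convex triangulation.
\end{remark}

\begin{remark}
Theorem B holds in every degree, but it is a statement about complex orientations.
Degree $12$ is special in that the arrangement $\nests$ alone forces the curve to
be dividing, and leaves exactly nine empty ovals to be met by a cubic. We do not
know whether $12$ is the least degree of a T-curve with a non-algebraic arrangement
of ovals, nor whether such T-curves exist in all large degrees.
\end{remark}

\end{document}
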